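\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue!60!black,citecolor=blue!60!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\iECC}{\mathsf{iECC}}
\newcommand{\fwd}{\mathsf{fwd}}
\newcommand{\back}{\mathsf{back}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\exc}{\mathsf{excess}}
\newcommand{\pack}{\mathsf{pack}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}

\newcounter{prot}
\newenvironment{protocol}[2]
  {\refstepcounter{prot}\label{#2}%
   \begin{tcolorbox}[breakable,enhanced,colback=black!4]\small
   \setlength{\parskip}{4pt}%
   \begin{center}\textbf{\underline{Protocol~\theprot: #1}}\end{center}}
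  {\end{tcolorbox}}
\newcommand{\party}[1]{\begin{center}\textbf{\fbox{#1}}\end{center}}

\begin{document}

\title{Interactive Error Correcting Codes with Optimal\\ Erasure Resilience and Positive Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy
\maketitle

\begin{abstract}
In an interactive error correcting code ($\iECC$), a sender transmits a message to a receiver who is allowed to talk back, while an adversary corrupts a fraction of everything the two parties say. Gupta, Kalai, and Zhang (STOC 2022) constructed a binary $\iECC$ of quadratic length that withstands a $\frac35-\epsilon$ fraction of erasures, and showed that $\frac23$ cannot be exceeded. With linear length, the best known resilience was $\frac6{11}-\epsilon$.

We close both gaps. For every $\epsilon>0$ we construct a deterministic, polynomial time binary $\iECC$ that sends an $n$-bit message with $O_\epsilon(n)$ bits of communication and is resilient to a $\frac23-\epsilon$ fraction of erasures.

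We also determine the optimal erasure resilience over every alphabet. With $q$ letters it is $\frac{q}{q+1}$, and it is $1-\max\{r,\frac{1-r}{q}\}$ if the receiver must speak in an $r$ fraction of the rounds. These values too are approached by efficient codes of positive rate.
\end{abstract}
\thispagestyle{empty}
\newpage
\tableofcontents
\newpage

\section{Introduction}

Alice has a message $x\in\{0,1\}^n$ for Bob, and an adversary may erase a constant fraction of the bits on the channel between them. If only Alice speaks, she is using an error correcting code. A large binary code contains two codewords that agree in about half of their positions, so the adversary defeats her by erasing half of the bits.

Gupta, Kalai, and Zhang~\cite{GKZ22} discovered that the parties do better if Bob speaks too. In their model of \emph{interactive error correcting codes} ($\iECC$s), the length of the conversation and the order of speaking are fixed in advance. Bob's bits can be erased just as Alice's can, and the adversary's budget is a fraction of the whole conversation. They constructed a binary $\iECC$ that is resilient to $\frac35-\epsilon$ erasures and has length $O_\epsilon(n^2)$. They also gave two simple attacks that together rule out any resilience above $\frac23$. Gupta and Zhang~\cite{GZ22,GZ23} then obtained length $O_\epsilon(n)$ at the lower resilience $\frac6{11}-\epsilon$. To our knowledge, no protocol of any length was known to exceed $\frac35$. This leaves the following question.

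\begin{center}
\emph{What is the largest fraction of erasures that an $\iECC$ can withstand,\\ and can it be reached with positive rate?}
\end{center}

We show that the answer is $\frac23$, and that neither positive rate nor efficiency costs anything in resilience.

\subsection{Our Results}

Our main theorem matches the impossibility bound of~\cite{GKZ22}.

\begin{theorem}\label{thm:intro-binary}
For every $\epsilon>0$ there is a deterministic $\iECC$ over the binary erasure channel that is resilient to $\frac23-\epsilon$ erasures and has communication complexity $O_\epsilon(n)$ on inputs of length $n$. For fixed $\epsilon$, both parties run in time polynomial in $n$.
\end{theorem}

This is the case $q=2$, $r=\frac13$ of a result that covers every alphabet and every division of the rounds between the parties. Put
\[
    R(q,r)=1-\max\Big\{r,\ \frac{1-r}{q}\Big\}.
\]

\begin{theorem}\label{thm:intro-general}
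Fix an integer $q\ge2$, a rational $r\in(0,1)$, and $\epsilon>0$. There is a deterministic polynomial time $\iECC$ over the $q$-ary erasure channel, of length $O(n)$, in which Bob speaks in an $r$ fraction of the rounds and which is resilient to $R(q,r)-\epsilon$ erasures.
\end{theorem}

The two attacks of~\cite{GKZ22} carry over to this setting and show that Theorem~\ref{thm:intro-general} is tight.

\begin{theorem}\label{thm:intro-upper}
Let $\epsilon>0$. No $\iECC$ over the $q$-ary erasure channel in which Bob speaks in an $r$ fraction of the rounds is resilient to $R(q,r)+\epsilon$ erasures. No $\iECC$ over this channel, whatever its speaking order, is resilient to $\frac{q}{q+1}+\epsilon$ erasures.
\end{theorem}

The function $R(q,r)$ is largest at $r=\frac1{q+1}$, where it equals $\frac{q}{q+1}$. Without interaction the threshold is $\frac{q-1}{q}$. So, against erasures, interaction is worth exactly one extra letter in the alphabet.

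\subsection{Related Work}

\subsubsection{Interactive Error Correcting Codes}

The closest works are~\cite{GKZ22} and~\cite{GZ22}. In their protocols Bob narrows the input down to two possibilities and then steers Alice toward a bit that distinguishes them. As observed in~\cite{GKZ22}, this template cannot go beyond $\frac35$. We use a different mechanism, but keep two ideas from these papers. The first is that Alice should include her state in her messages, so that Bob can list decode it. The second, from~\cite{GZ22}, is that she should send only a segment of an encoding of $x$ at a time. The same question for $\frac35$ with positive rate was left open in~\cite{GZ22}.

For bit flips, Efremenko, Kol, Saxena, and Zhang~\cite{EKSZ22} constructed an $\iECC$ whose resilience exceeds the non-interactive limit of $\frac14$, and Gupta and Zhang~\cite{GZ23} proved an upper bound of $\frac{13}{47}$. Our results do not apply to bit flips.

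\subsubsection{Codes with Feedback and Interactive Coding}

Codes with feedback go back to Berlekamp~\cite{Ber64}. There the feedback is noiseless and is not counted in the length. Recent work studies how few bits or rounds of such feedback suffice~\cite{GGZ23,BEKSZ25}. In interactive coding, initiated by Schulman~\cite{Sch96}, both parties have inputs. The adversary can then silence whoever speaks less, so the erasure resilience is at most $\frac12$, and this is achievable over the binary alphabet~\cite{GZ22opt}.

\subsubsection{Symmetry Breaking}

Two of our ingredients have counterparts in distributed computing. Letting an identifier determine a speed, with exponentially separated speeds, recalls the leader election algorithm of Frederickson and Lynch~\cite{FL87}. To reduce the number of speeds we adapt the color reduction of Cole and Vishkin~\cite{CV86}, in the bounded degree form of Goldberg, Plotkin, and Shannon~\cite{GPS88}.

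\section{Technical Overview}

In this overview the alphabet is $\{+1,-1\}$, and we ignore terms that vanish with $\epsilon$. We first describe a very long protocol with resilience $\frac23$. It is enough to determine the optimal resilience, and a reader interested only in that number can stop after Section~\ref{sec:simple}. We then explain how to make the length linear.

\subsection{A Simple $2/3$ Protocol}

The protocol is a sequence of \emph{chunks}. In each chunk Alice sends one bit twice, and Bob answers with one bit. We want Bob to succeed whenever more than one bit per chunk survives on average.

Bob just echoes the last bit he received. Alice regards $x$ as an integer, and may change her bit only once every $D^x$ chunks, where $D$ is a large constant. We call $D^x$ her \emph{pace}, and call an Alice with a smaller pace \emph{faster}. Subject to this restriction, she keeps the sum of her own bits, one per chunk, close to minus the sum of the bits that she receives. Thus she alternates when she hears nothing, and she contradicts Bob when she hears him.

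Suppose that what Bob sees could also have come from an Alice with input $y>x$. This slower Alice is constant on long intervals, so all the bits that Bob receives in such an interval have one value $\sigma$. Until the first of them arrives, only Bob's bits survive, which is at most one bit per chunk. From then on Bob sends $\sigma$. Let $a_t$ be the bit of the real Alice in chunk $t$, and let $b_t\in\{\sigma,0\}$ be what she receives, with $0$ for an erasure. Her two bits can survive only if $a_t=\sigma$, so the number of survivors in the chunk is at most
\[
    (1+\sigma a_t)+\sigma b_t=1+\sigma(a_t+b_t).
\]
The real Alice is fast enough to make $a_t+b_t$ average to zero over the interval. Hence only one bit per chunk survives, and the adversary has erased $\frac23$ of the communication. With any smaller budget, Bob is right to output the \emph{slowest} Alice that explains what he saw.

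\subsection{Achieving Positive Rate}

The protocol above has length $D^{2^n}$, because every input needs its own pace. For linear length we can afford only constantly many paces. It is natural to split the protocol into \emph{blocks} of constant length, and to let the pace in each block be a symbol of a codeword $H(x)$. This fails. The argument above charges the adversary only in the world of the faster Alice. If $x$ is faster in half of the blocks and $y$ in the other half, the adversary can always deliver Bob's bits to whichever Alice is currently slower, and the resilience drops back to $\frac12$. We need the \emph{same} Alice to be the faster one nearly all the time.

\paragraph{Ranks.} We give Alice a \emph{rank}, a string of constant length that she writes from left to right during the protocol. Her pace is determined first by her rank, and ties are broken by the current symbol of $H(x)$. Once the ranks of two Alices differ, their lexicographic order can never change. Before that time, breaking ties by $H$ is good enough as long as Bob or the real Alice hears almost nothing. So it suffices to make the ranks differ soon after both parties start to hear each other.

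\paragraph{A side channel.} For this the parties must exchange more than echoes. They cannot set aside rounds for the purpose, since the adversary would erase exactly those. Instead, we replace each bit by a long constant string, and flip a sparse set of its positions to encode a \emph{tag}. Anyone who sees a small constant fraction of the string recovers the bit exactly, and recovers the tag up to a list of constant size. We group blocks into \emph{megablocks}, and the tags of one megablock encode a \emph{note}. Alice's note describes her state. Bob's note is again an echo: it is the last list of notes that he decoded. In this way Alice learns a short list that contains the notes of the other Alices whom Bob considers possible.

\paragraph{Separating the ranks.} If Alice sees a note that disagrees with $H(x)$ in position $i$, she records her own value at $i$. No honest record of the other Alice can contain this fact, so their records now differ. The record is much shorter than $H(x)$, but not of constant length. She therefore keeps a second record, of the positions where her first record differs from those of the others, and so on. Each record is updated half as often as the previous one, and the last is her rank. A difference passes down this hierarchy with delays that form a geometric series, whose sum is a small fraction of the protocol. Nobody ever waits for an acknowledgment, and nothing that has been written is changed. For this reason, spurious entries in the lists do no harm.

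\subsection{Discussion}

We have not optimized the dependence on $\epsilon$. The constant in $O_\epsilon(n)$ is doubly exponential in a power of $1/\epsilon$, and the exponent of the running time depends on $\epsilon$. Finding the best rate at a given resilience remains open. So does the optimal resilience to bit flips, where a sparse tag could be removed at almost no cost.

\section{Preliminaries and Definitions}

\paragraph{Notation.} We write $[m]=\{1,\dots,m\}$, and $z[i]$ for the $i$'th symbol of a string $z$. The channel alphabet is $\bbZ_q$ and the erasure symbol is $\bot$. Logarithms are base $2$, and $\one[\cdot]$ is the indicator of a condition. Throughout, $\eta\le\frac12$ is the reciprocal of a positive integer, and
\[
    D=q^2/\eta .
\]

\subsection{Classical Error Correcting Codes}

Given sets $S_1,\dots,S_m$, we say that a word $z$ of length $m$ has a \emph{hit} at $i$ if $z[i]\in S_i$. We need codes for which the codewords with many hits can be listed efficiently. Such codes are standard. For completeness we derive the form we use from the Guruswami--Sudan algorithm.

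\begin{theorem}[\cite{GS99}]\label{thm:GS}
Given $N$ distinct points of $\bbF^2$, where $\bbF$ is a finite field, and an integer $d\ge1$, one can list all polynomials of degree at most $d$ whose graphs contain more than $\sqrt{dN}$ of the points, in time polynomial in $N$ and $|\bbF|$.
\end{theorem}

\begin{theorem}\label{thm:code}
For all $\eta$ and $\ell\ge1$ there are an alphabet $\Gamma$ and integers $L,c$ with the following property. For all large enough $k$ and all $m\ge ck$, there is a code $E:\{0,1\}^k\to\Gamma^m$ such that:
\begin{enumerate}[label=(\roman*)]
    \item The encodings of distinct messages agree in at most $\eta m$ positions.
    \item For any sets $S_1,\dots,S_m\subseteq\Gamma$ of size at most $\ell$, at most $L$ messages have an encoding with at least $\eta m$ hits.
\end{enumerate}
Encoding, and listing the messages in (ii), take deterministic time polynomial in $m$.
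\end{theorem}

\begin{proof}
We begin with a counting bound. If words of length $m$ pairwise agree in at most $\delta^2m/(2\ell)$ positions, then at most $2\ell/\delta$ of them have $\delta m$ or more hits. Otherwise take $w=\lfloor2\ell/\delta\rfloor+1$ such words. By inclusion--exclusion, their hits cover at least $w\delta m-\binom w2\delta^2m/(2\ell)\ge w\delta m/2>\ell m$ pairs $(i,\gamma)$ with $\gamma\in S_i$, and there are not that many pairs.

Let $\theta=\eta^2/(18\ell)$, $|\Gamma|=\lceil4^{1/\theta}\rceil$ and $f=\lceil\log m\rceil$. A word in $\Gamma^f$ agrees in at least $\theta f$ positions with at most $2^f|\Gamma|^{f-\theta f}\le2^{-f}|\Gamma|^f$ words. So greedy search finds, in time polynomial in $m$, an inner code $\bbF_{2^f}\to\Gamma^f$ with pairwise agreement at most $\theta f$. View a message as a polynomial over $\bbF_{2^f}$ of degree at most $d=\lceil k/f\rceil$. Evaluate it at $m'=\lfloor m/f\rfloor$ points, apply the inner code to each value, and pad with a fixed symbol to length $m$. For large $c$ and $k$ we have $d\le\eta\theta m'/4$ and $f\le\theta m$.

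Two codewords agree in at most $df+\theta fm'+f\le3\theta m$ positions. This gives (i), and the counting bound with $\delta=\eta$ gives (ii). To find the list, note that a codeword with $\eta m$ hits has at least $\eta m'/3$ inner words with at least $\eta f/3$ hits each. By the counting bound with $\delta=\eta/3$, each evaluation point has at most $6\ell/\eta$ values whose inner word has that many hits. We find these by exhaustive search. Since $(\eta m'/3)^2>d\cdot6\ell m'/\eta$, Theorem~\ref{thm:GS} recovers the polynomial. We discard outputs that are not messages or have too few hits.
\end{proof}

\subsection{Interactive Error Correcting Codes}

We use the model of~\cite{GKZ22}, with a general alphabet.

\begin{definition}[Interactive Error Correcting Code]
A $q$-ary $\iECC$ is a family of two-party protocols, one for each input length $n$. In each round one party sends one symbol of $\bbZ_q$. The number of rounds and the speaker of each round depend only on $n$. Alice starts with $x\in\{0,1\}^n$, and Bob ends by outputting a string. The adversary may replace symbols by $\bot$ in transit, and the sender is not told when this happens.

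The $\iECC$ is \emph{resilient to $\rho$ erasures} if, for all large enough $n$ and all $x$, Bob outputs $x$ with probability $1$ whenever at most a $\rho$ fraction of all the symbols are erased.
\end{definition}

\section{Interactive Error Correcting Codes with Optimal Resilience}\label{sec:simple}

\subsection{Protocol Outline}

We describe the echo mechanism as a subroutine, called a \emph{block}, which both of our protocols use. A block consists of $P$ chunks. In each chunk Alice sends a symbol and then Bob sends a symbol. Each of the two is either \emph{heard} correctly or lost. Alice has a \emph{pace} $\tau$, a divisor of $P$ that Bob does not know.

Alice would like to use all symbols equally often, except that she avoids a symbol when she hears it from Bob. She keeps track of how much she has overused each symbol, and always picks the least overused one. This is the familiar rounding rule of sigma--delta modulation and of the chairman assignment problem (see~\cite{Tij80}).

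\subsection{Formal Protocol}

\begin{protocol}{A Block of $P$ Chunks with Pace $\tau$}{prot:block}
\party{Alice}
Alice divides the chunks into $P/\tau$ consecutive \emph{runs} of length $\tau$. She holds a number $d(\sigma)$ for each $\sigma\in\bbZ_q$, initially $0$. At the start of a run she picks the symbol $\sigma$ with the smallest $d(\sigma)$, breaking ties in a fixed way. She sends it in every chunk of the run.

Let $a_t$ be her symbol in chunk $t$, and let $e_t$ be Bob's reply. Define a probability distribution $w_t$ on $\bbZ_q$ as follows.
\begin{itemize}
    \item If she does not hear $e_t$, then $w_t$ is uniform on $\bbZ_q$.
    \item If she hears $e_t$, then $w_t$ is uniform on $\bbZ_q\setminus\{e_t\}$.
\end{itemize}
At the end of chunk $t$ she adds $\one[a_t=\sigma]-w_t(\sigma)$ to $d(\sigma)$, for every $\sigma$.

\party{Bob}
Bob's reply $e_t$ is the last symbol that he has heard in this block, up to and including chunk $t$. If he has heard none, $e_t=0$.
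\end{protocol}

\subsection{Analysis}

For a set $I$ of chunks, let $\fwd(I)$ be the number of chunks of $I$ in which Bob hears Alice, and let $\back(I)$ be the number in which Alice hears Bob. Define
\[
    \score(I)=q\cdot\fwd(I)+\back(I),\qquad\exc(I)=\score(I)-|I|.
\]
The excess is additive over disjoint sets, and $\exc(I)\le q|I|$ always holds.

Bob's \emph{view} of a block is the string in $(\bbZ_q\cup\{\bot\})^P$ that he receives. A pace \emph{fits} a view if some execution of Protocol~\ref{prot:block} with that pace produces the view.

\begin{lemma}\label{lem:interval}
Consider an execution with pace $\tau$. If $I$ is an interval of chunks in which all the symbols that Bob hears are equal, then $\exc(I)\le q^2\tau$.
\end{lemma}

\begin{proof}
The numbers $d(\sigma)$ always sum to $0$. The number $d(\sigma)$ can increase only during a run in which Alice sends $\sigma$. At the start of such a run it is the smallest, and so is at most $0$. It then grows by at most $1$ per chunk. Hence every $d(\sigma)$ is always at most $\tau$, and therefore also at least $-(q-1)\tau$. It follows that for every interval $I'$ and every $\sigma$,
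\begin{equation}\label{eq:balance}
    \sum_{t\in I'}\big(\one[a_t=\sigma]-w_t(\sigma)\big)\le q\tau.
\end{equation}

A chunk in which Bob does not hear Alice has excess at most $0$. So we may assume that he hears some symbol $\sigma$ in $I$, and it suffices to bound the excess of the part $I'$ of $I$ that begins with the first chunk in which he does. For $t\in I'$ we have $e_t=\sigma$. By the definition of $w_t$, this gives $\back(\{t\})=1-q\,w_t(\sigma)$. Also $\fwd(\{t\})\le\one[a_t=\sigma]$, since Bob hears only $\sigma$. Thus
\[
    \exc(\{t\})\le q\big(\one[a_t=\sigma]-w_t(\sigma)\big),
\]
and we conclude by~\eqref{eq:balance}.
\end{proof}

\begin{lemma}\label{lem:echo}
Consider an execution of a block $I$ with pace $\tau$, and suppose that the pace $\tau'$ fits Bob's view.
\begin{enumerate}[label=(\roman*)]
    \item If $\tau'\ge D\tau$, then $\exc(I)\le\eta P$.
    \item If $\tau'\ge D\tau$ or $\tau\ge D\tau'$, then $\exc(I)\le\eta P+\back(I)$.
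\end{enumerate}
\end{lemma}

\begin{proof}
Since $\tau'$ fits, the symbols that Bob hears are equal within each of the $P/\tau'$ runs of length $\tau'$. Lemma~\ref{lem:interval} gives $\exc(I)\le q^2\tau P/\tau'$, which proves (i).

For (ii), it remains to treat $\tau\ge D\tau'$. Take an execution with pace $\tau'$ that gives Bob the same view. It has the same value of $\fwd(I)$, and $\tau$ fits its view. Applying (i) to that execution shows that $q\cdot\fwd(I)\le(1+\eta)P$, which is the claim.
\end{proof}

\begin{theorem}\label{thm:simple}
For every $q\ge2$ and every $\eta$, there is a $q$-ary $\iECC$ of length $(q+1)D^{2^n}$ that is resilient to $\frac q{q+1}-\eta$ erasures.
\end{theorem}

\begin{proof}
Identify the inputs with the integers $0,\dots,2^n-1$. The parties run one block with $P=D^{2^n}$, and Alice uses the pace $D^x$. She transmits each of her symbols $q$ times, and it is heard if at least one copy survives. Bob transmits each of his symbols once. At the end he outputs the largest $y$ such that $D^y$ fits his view.

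The true pace fits, so $y\ge x$. Suppose $y>x$. The number of unerased symbols is at most the score of the block, which is at most $(1+\eta)P$ by Lemma~\ref{lem:echo}(i). So the erased fraction is at least $1-\frac{1+\eta}{q+1}>\frac q{q+1}-\eta$.
\end{proof}

\section{Optimal Resilience with Positive Rate}\label{sec:main}

Fix $q$, $\epsilon$, and $r=\frac v{u+v}$, where $u,v$ are positive integers. Choose $\eta\le\frac{\epsilon}{6(q+1)}$. In this section a \emph{constant} is a quantity that depends only on these parameters, and $n$ is sufficiently large.

\subsection{Protocol Overview}

The protocol has $J$ megablocks. A megablock has $B$ blocks, and a block has $P$ chunks. Here $P$ is a constant, $J=\Theta(n^{1/3})$ and $B=\Theta(n^{2/3})$. We write $m=BP$ for the number of chunks in a megablock, and $T=Jm$ for the total number. Every block is an execution of Protocol~\ref{prot:block}. We now define the objects that determine Alice's pace in it.

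\paragraph{Packets.} Let $Q=2/\eta$ and $\ell=Q^2$. Apply Theorem~\ref{thm:code} to $(\eta,\ell)$ to get $\Gamma$, $L$ and $c$. Let $\Omega$ be the set of all functions $\phi:\Gamma\to[Q]$, which has constant size. The \emph{packet} with symbol $\sigma\in\bbZ_q$ and \emph{tag} $\gamma\in\Gamma$ is the string in $\bbZ_q^\Omega$ given by
\[
    \pack(\sigma,\gamma)[\phi]=\sigma+\one[\phi(\gamma)=1]\pmod q.
\]
This is a biased long code of $\gamma$ (cf.~\cite{BGS98}), shifted by $\sigma$. In each chunk Alice sends $u$ copies of a packet, and then Bob sends $v$ copies of a packet. Such a message is \emph{heard} if more than an $\eta$ fraction of it is unerased. Messages that are not heard are ignored.

\begin{lemma}\label{lem:packet}
A party who hears a message can determine its symbol, and a set of at most $\ell$ tags that contains its tag.
\end{lemma}

\begin{proof}
The party knows the packet at more than $\eta|\Omega|$ positions. Only $|\Omega|/Q=\eta|\Omega|/2$ positions of the packet differ from $\sigma$, so $\sigma$ is the majority of the known values. Suppose that $w$ tags are compatible with these values. Every known position $\phi$ takes the value $1$ on all of these tags or on none of them. Hence
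\[
    \eta<Q^{-w}+(1-1/Q)^w\le2e^{-w/Q},
\]
and so $w<Q\ln Q\le\ell$.
\end{proof}

\paragraph{The encoded input.} Apply Theorem~\ref{thm:code} again, now to $(\eta,L)$. Call the resulting alphabet $\Sigma=\{0,\dots,s-1\}$, and let $c'$ be the resulting length constant. Let $J=2^g$ be the least power of two with $J^3\ge n$, and let $B=c'J^2$. We obtain a code
\[
    H:\{0,1\}^n\to\Sigma^{JB}
\]
with one symbol for each block. We write $H_j(x)\in\Sigma^B$ for the segment that belongs to megablock $j$. By Theorem~\ref{thm:code}(i), if $x\ne y$ then $H(x)$ and $H(y)$ agree on at most $\eta JB$ blocks. In particular, $H_j(x)=H_j(y)$ for at most $\eta J$ values of $j$.

\paragraph{Labels.} Let $h_0$ be a constant such that $2^{1-h_0}\le\eta$, and $L^2(2h+4)\le2^h$ for all $h\ge h_0$. Alice keeps binary strings $z_{h_0},\dots,z_g$, called \emph{labels}, which are initially empty. We also let $z_{g+1}$ be $H(x)$, written with $\lceil\log s\rceil$ bits per symbol. It never changes.

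For $h_0\le h\le g$, Alice appends an \emph{entry} of exactly $2^h$ bits to $z_h$ at the end of each megablock whose number is a multiple of $2^{g-h}$. Thus $z_h$ never has more than $4^h$ bits. We write $z_h^{(j)}$ for the value of $z_h$ at the start of megablock $j$. Its length depends only on $h$ and $j$.

A \emph{fact} about a binary string $z$ is a pair $(i,z[i])$ with $1\le i\le|z|$. An entry of $z_h$ encodes a set of at most $L^2$ facts about $z_{h+1}$. There is room for this. For $h<g$, a fact or an unused slot takes $2h+4$ bits. For $h=g$ it takes $3g+O(1)$ bits, and $L^2(3g+O(1))\le2^g$ for large $n$.

\paragraph{Ranks.} Alice's \emph{rank} $\rho_j$ in megablock $j$ is the integer whose binary expansion is $z_{h_0}^{(j)}$, padded on the right with zeros to $4^{h_0}$ bits. So $0\le\rho_j<K$ for the constant $K=2^{4^{h_0}}$.

\paragraph{Notes.} A \emph{note of Alice} for megablock $j$ has the form
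\[
    \nu_j=\big(j,\ H_j(x),\ z_{h_0}^{(j)},\dots,z_g^{(j)}\big).
\]
It \emph{specifies} a prefix of each label, and the $j$'th segment of $z_{g+1}$. Any tuple whose parts have these lengths is \emph{well formed}. A \emph{note of Bob} is a set of at most $L$ well formed notes of Alice.

The labels have fewer than $2J^2\le2B$ bits in total. So a note of either kind can be written with exactly $k=\kappa B$ bits, for the constant $\kappa=L(\lceil\log s\rceil+4)$. Let $P$ be the least multiple of $D^{sK}$ that is at least $c\kappa$. Then $m\ge ck$, so our first application of Theorem~\ref{thm:code} provides a code $E:\{0,1\}^k\to\Gamma^m$.

In each megablock, a party uses the $m$ symbols of the encoding of their note under $E$ as the tags of their $m$ packets. A party \emph{reads} the megablock if they hear at least $\eta m$ of the other party's messages in it. In that case they apply Theorem~\ref{thm:code}(ii) to the sets of tags from Lemma~\ref{lem:packet}, using the empty set for messages not heard. This gives a list of at most $L$ strings that contains the note that was sent. Strings that are not well formed are dropped.

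\subsection{Formal Protocol}

\begin{protocol}{Positive Rate $\iECC$ with Optimal Erasure Resilience}{prot:main}
\party{Alice}
Besides her labels, Alice holds a set $\cN$ of at most $L^2$ notes, initially empty. In megablock $j=1,\dots,J$ she does the following.
\begin{enumerate}
    \item Her note is $\nu_j$. In block $b\in[B]$, the symbols of her packets follow Protocol~\ref{prot:block} with pace
    \[
        \tau_{j,b}=D^{\,s\rho_j+H_j(x)[b]}.
    \]
    \item At the end of the megablock, if she has read it, she replaces $\cN$ by the union of the notes of Bob on her list.
    \item Then, for each $h\in\{h_0,\dots,g\}$ such that $2^{g-h}$ divides $j$, she appends an entry to $z_h$. For each $\nu\in\cN$, she looks for the first position $i$ of $z_{h+1}^{(j)}$ at which $\nu$ specifies a bit different from $z_{h+1}^{(j)}[i]$. If there is one, she includes the fact $(i,z_{h+1}^{(j)}[i])$. The entry contains no other facts.
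\end{enumerate}

\party{Bob}
In every block, the symbols of Bob's packets follow Protocol~\ref{prot:block}. If he reads megablock $j$, he lets $\Lambda_j$ be his list of notes of Alice for megablock $j$. His own note in megablock $j$ is $\Lambda_{j'}$, where $j'$ is the last megablock before $j$ that he read. If there is none, his note is the empty set.

\textbf{Listing candidates.} At the end of the protocol, let $j^*$ be the last megablock that he read. For block $b$ of a megablock $j$ that he read, let $S_{j,b}\subseteq\Sigma$ consist of the $b$'th symbols of the segments that appear in $\Lambda_j$. For the other blocks let $S_{j,b}=\emptyset$. Using Theorem~\ref{thm:code}(ii), he computes the set $X$ of all $y$ such that $H(y)$ has at least $\eta JB$ hits in these sets.

A \emph{candidate} is a pair $\omega=(y,\nu)\in X\times\Lambda_{j^*}$. Let $z_h(\omega)$, for $h_0\le h\le g$, be the labels in $\nu$, and let $z_{g+1}(\omega)$ be $H(y)$ in binary. For $j\le j^*$, truncating the labels to the appropriate lengths defines $z_h^{(j)}(\omega)$. Alice's formulas, with $y$ in place of $x$, then define $\nu_j(\omega)$, $\rho_j(\omega)$ and $\tau_{j,b}(\omega)$.

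\textbf{Checking candidates.} The candidate $\omega$ is \emph{consistent} if:
\begin{enumerate}[label=(C\arabic*),leftmargin=3em]
    \item $\nu_j(\omega)\in\Lambda_j$ for every megablock $j$ that Bob read.
    \item For $h_0\le h\le g$, every entry of $z_h(\omega)$ encodes a set of facts about $z_{h+1}(\omega)$.
    \item For all $j\le j^*$ and $b\in[B]$, the pace $\tau_{j,b}(\omega)$ fits his view of block $b$ of megablock $j$.
\end{enumerate}

\textbf{Output.} He picks a consistent candidate $\omega=(y,\nu)$ with the largest rank $\rho_{j^*}(\omega)$, and outputs $y$. If he read no megablock, or no candidate is consistent, he outputs $0^n$.
\end{protocol}

The exponent of every pace is less than $sK$, so every pace divides $P$, as Protocol~\ref{prot:block} requires.

\subsection{Analysis}

Fix an execution in which Alice has input $x$. Symbols written without $\omega$ refer to the real Alice. Call a megablock \emph{live} if both parties read it. Every live megablock is at most $j^*$.

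\subsubsection{Correctness Lemmas}

We first show that Bob's list contains the truth, unless the score is small.

\begin{lemma}\label{lem:truth}
If $\exc([T])>2q\eta T$, then $(x,\nu_{j^*})$ is a consistent candidate.
\end{lemma}

\begin{proof}
In a megablock that Bob does not read, $\fwd<\eta m$ and $\back\le m$, so its excess is at most $q\eta m$. Any megablock has excess at most $qm$. If Bob read fewer than $\eta J$ megablocks, the total excess would be at most $2q\eta T$. So he reads at least $\eta J$ of them.

For each megablock $j$ that he reads, $\nu_j\in\Lambda_j$. This gives $H(x)$ at least $\eta JB$ hits, so $x\in X$. Labels change only by appending, so the truncations of the labels in $\nu_{j^*}$ are Alice's actual earlier labels. Hence (C1) holds. A fact about a prefix of a string is a fact about the string, so (C2) holds. The actual execution witnesses (C3).
\end{proof}

The next lemma says that a wrong candidate cannot keep Alice's rank for long while both parties are reading.

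\begin{lemma}\label{lem:separate}
Let $\omega=(y,\nu)$ be a consistent candidate with $y\ne x$. Then $\rho_j(\omega)=\rho_j$ for at most $3\eta J$ live megablocks $j$.
\end{lemma}

\begin{proof}
Let $j_1<j_2<\cdots$ be the live megablocks. For $h_0\le h\le g$, let $\lambda_h$ be the number of live $j$ with $z_h^{(j)}(\omega)=z_h^{(j)}$. Labels that differ at some time differ at all later times, so these megablocks are exactly $j_1,\dots,j_{\lambda_h}$. We must bound $\lambda_{h_0}$. We use two observations.

\begin{enumerate}[label=(\alph*)]
    \item \emph{If $j\ge j_{p+1}$, then in Step 3 of megablock $j$ the set $\cN$ contains $\nu_{j'}(\omega)$ for some $j'$ with $j_p\le j'<j$.}

    Let $j''\le j$ be the last megablock that Alice has read by then, so $j''\ge j_{p+1}$. Bob read $j_p$, so his note in megablock $j''$ was $\Lambda_{j'}$ for some $j'$ with $j_p\le j'<j''$. This note is on Alice's list, and it contains $\nu_{j'}(\omega)$ by (C1).

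    \item \emph{Suppose that Alice appends an entry to $z_h$ in megablock $j<j^*$, at a time when $\cN$ contains a note $\nu_{j'}(\omega)$ that disagrees with some bit of $z_{h+1}^{(j)}$. Then $z_h^{(j+1)}(\omega)\ne z_h^{(j+1)}$.}

    Indeed, her entry contains a pair $(i,z_{h+1}^{(j)}[i])$ with $z_{h+1}^{(j)}[i]\ne z_{h+1}(\omega)[i]$. By (C2), the corresponding entry of $z_h(\omega)$ does not contain this pair.
\end{enumerate}

\paragraph{The first label.} We claim that $\lambda_g\le\eta J+2$. Let $1\le p\le\lambda_g-2$. Alice appends to $z_g$ in every megablock, and in particular in $j_{p+1}$. By (a), at that time $\cN$ contains $\nu_{j'}(\omega)$ for some $j'$ with $j_p\le j'<j_{p+1}$. If $H_{j'}(y)\ne H_{j'}(x)$, then by (b) the two versions of $z_g$ differ at the start of $j_{p+2}$, contrary to $p+2\le\lambda_g$. So $H_{j'}(y)=H_{j'}(x)$. Different values of $p$ give different $j'$, and there are at most $\eta J$ such $j'$. This proves the claim.

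\paragraph{The remaining labels.} Let $h_0\le h<g$ and $W=2^{g-h}$. We claim that $\lambda_h\le\lambda_{h+1}+W+1$. Put $p=\lambda_{h+1}+1$, and suppose to the contrary that $\lambda_h\ge p+W+1$. One of the $W$ consecutive integers starting at $j_{p+1}$ is a multiple of $W$. Call it $j$, and note that
\[
    j<j_{p+1}+W\le j_{p+W+1}.
\]
Alice appends to $z_h$ in megablock $j$. By (a), at that time $\cN$ contains $\nu_{j'}(\omega)$ for some $j'$ with $j_p\le j'<j$. By the choice of $p$, the two versions of $z_{h+1}$ already differ at the start of $j_p$. So this note disagrees with a bit of $z_{h+1}^{(j)}$. By (b), the two versions of $z_h$ differ at the start of $j_{p+W+1}$, a contradiction.

\medskip
Adding up these bounds, for large $n$ we get
\[
    \lambda_{h_0}\le\eta J+2+\sum_{h=h_0}^{g-1}\big(2^{g-h}+1\big)\le\eta J+2^{1-h_0}J+g\le3\eta J.\qedhere
\]
\end{proof}

We can now show that a wrong candidate with a large rank is expensive for the adversary.

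\begin{lemma}\label{lem:wrong}
Let $\omega=(y,\nu)$ be a consistent candidate with $y\ne x$ and $\rho_{j^*}(\omega)\ge\rho_{j^*}$. Then $\exc([T])\le(5q+2)\eta T$.
\end{lemma}

\begin{proof}
Taking prefixes of equal length preserves the weak lexicographic order. Hence $\rho_j(\omega)\ge\rho_j$ for all $j\le j^*$. Assign block $b$ of megablock $j$ to the first of the following cases that applies. In Cases 2--5 we have $j\le j^*$, so $\tau_{j,b}(\omega)$ fits Bob's view by (C3).

\begin{description}
    \item[Case 1:] \emph{Bob did not read megablock $j$.} As in Lemma~\ref{lem:truth}, such a megablock has excess at most $q\eta m$. These blocks contribute at most $q\eta T$ in total.

    \item[Case 2:] \emph{$\rho_j(\omega)>\rho_j$.} The exponent of $\tau_{j,b}(\omega)$ exceeds that of $\tau_{j,b}$ by at least $s-(s-1)=1$. By Lemma~\ref{lem:echo}(i), the block has excess at most $\eta P$.

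    \item[Case 3:] \emph{Megablock $j$ is live.} Now $\rho_j(\omega)=\rho_j$. By Lemma~\ref{lem:separate}, these blocks contain at most $3\eta T$ chunks. They contribute at most $3q\eta T$.

    \item[Case 4:] \emph{$H_j(y)[b]=H_j(x)[b]$.} There are at most $\eta JB$ such blocks. They contribute at most $q\eta T$.

    \item[Case 5:] \emph{All other blocks.} The ranks are equal and the symbols of $H$ differ, so one of the two paces is at least $D$ times the other. By Lemma~\ref{lem:echo}(ii), such a block $I$ has excess at most $\eta P+\back(I)$. It lies in a megablock that Alice did not read, and she hears fewer than $\eta m$ messages in each of those. So the terms $\back(I)$ sum to at most $\eta T$.
\end{description}

The terms $\eta P$ from Cases 2 and 5 sum to at most $\eta T$. The total excess is therefore at most $(q+3q+q+1+1)\eta T$.
\end{proof}

\subsubsection{Main Theorem: Optimal Erasure Resilience}

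\begin{theorem}\label{thm:main}
Consider an execution of Protocol~\ref{prot:main} in which an $\alpha$ fraction of Alice's symbols and a $\beta$ fraction of Bob's symbols are left unerased. If
\[
    q\alpha+\beta\ge1+\epsilon,
\]
then Bob outputs $x$. The protocol has length $O(n)$, and both parties run in deterministic polynomial time.
\end{theorem}

\begin{proof}
At most an $\eta$ fraction of a message that is not heard is unerased. So $\alpha\le\fwd([T])/T+\eta$ and $\beta\le\back([T])/T+\eta$. Since $\epsilon\ge6(q+1)\eta$, we get
\[
    \exc([T])\ge\big(q\alpha+\beta-1-(q+1)\eta\big)T\ge(5q+5)\eta T.
\]
By Lemma~\ref{lem:truth}, $(x,\nu_{j^*})$ is a consistent candidate. By Lemma~\ref{lem:wrong}, every consistent candidate with a different input has a strictly smaller rank. So Bob outputs $x$.

The length is $(u+v)|\Omega|T$, where $T=c'PJ^3\le8c'Pn$. Packets and blocks have constant size. In particular, Bob can test whether a pace fits his view of a block by trying all $2^P$ possibilities for which of his messages Alice heard. The codes $E$ and $H$ are handled in polynomial time by Theorem~\ref{thm:code}. Finally, there are only constantly many candidates, and each is checked in polynomial time.
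\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:intro-binary} and~\ref{thm:intro-general}]
In Protocol~\ref{prot:main}, Bob speaks in a $\frac{v}{u+v}=r$ fraction of the rounds. Let $\mu=\max\{r,\frac{1-r}q\}\le1$. If at most a $1-\mu-\epsilon$ fraction of all the symbols are erased, then
\[
    \mu+\epsilon\le(1-r)\alpha+r\beta\le\mu\,(q\alpha+\beta).
\]
Thus $q\alpha+\beta\ge1+\epsilon$, and Theorem~\ref{thm:main} applies. This proves Theorem~\ref{thm:intro-general}. Taking $q=2$, $u=2$ and $v=1$ gives Theorem~\ref{thm:intro-binary}.
\end{proof}

\section{Impossibility Bound}

The following argument is that of~\cite{GKZ22}, stated for a general alphabet.

\begin{proof}[Proof of Theorem~\ref{thm:intro-upper}]
Fix $n$, and let $r$ be the fraction of the rounds in which Bob speaks. He must be correct with probability $1$ on each of the finitely many inputs and permitted erasure patterns. So we may fix any randomness and assume that the protocol is deterministic.

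The first attack erases everything that Alice sends. It erases a $1-r$ fraction of the rounds, and Bob's view does not depend on $x$.

The second attack erases everything that Bob sends. Alice's symbols then depend only on her input. Let $N=2^n$. In each of her rounds, at least $N^2/q-N$ ordered pairs of distinct inputs lead to the same symbol, by convexity. Hence some two inputs agree in at least a $\frac1q-\frac1N$ fraction of her rounds. The adversary also erases the rounds in which they disagree, and Bob has the same view for both. The erased fraction is at most $1-\frac{1-r}q+2^{-n}$.

The cheaper attack erases at most an $R(q,r)+2^{-n}$ fraction of the rounds. Finally, $\max\{r,\frac{1-r}q\}\ge\frac1{q+1}$ for every $r$, so $R(q,r)\le\frac q{q+1}$.
\end{proof}

\end{document}
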